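\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newenvironment{proof}{\medskip\noindent{\bf Proof.}\ }{\hspace*{\fill}\rule{7pt}{7pt}\par\medskip}

\title{\bf THE POSITIVE SEMIDEFINITENESS CONSTRAINT AND THE LENGTH OF
LIFT-AND-PROJECT PROOFS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goemans and Tun\c{c}el showed that positive semidefiniteness does not lower the
worst-case rank of the Lov\'asz-Schrijver procedures. We prove corresponding
results for the number of cuts, where a cut may be reused freely. For $d=2k+1$,
deriving $\sum_{i=1}^d x_i\le k$ from $\sum_{i=1}^d x_i\le k+\frac12$ takes at
least $\binom dk$ semidefinite cuts, while fewer than $2\binom dk$ simple
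lift-and-project cuts suffice. Refuting $\sum_{i=1}^d x_i=k+\frac12$ takes
$d^{\Theta(\log d)}$ cuts of either kind. Thus semidefinite cuts do not
polynomially simulate Chv\'atal-Gomory cuts. For infeasible systems of
polynomially many clauses, the worst case is $2^{\Theta(d)}$ cuts of either kind.
\end{abstract}

\noindent{\bf Keywords:} Lift-and-project, semidefinite lifting, cutting-plane
proofs, integer programming

\noindent{\bf AMS Subject Classification:} 90C10, 90C22, 03F20

\section{Introduction}

The procedures $N$ and $N_+$ of Lov\'asz and Schrijver (1991) reach the integer
hull of any polytope in $[0,1]^d$ within $d$ iterations. The second differs from
the first by a positive semidefiniteness constraint. Goemans and Tun\c{c}el
(2001), and independently Cook and Dash (2001), proved that even $N_+$ can need
all $d$ iterations. This settles the worst case for the rank. An iteration,
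however, adds every available inequality, whereas a cutting-plane algorithm pays
for each one. A rank of $d$ shows only that $d$ cuts are needed, and the general
upper bound is $2^d-1$.

Lower bounds on the number of cuts have mostly concerned restricted proofs. Dash
(2005) obtained exponential bounds for the weaker operator $N_0$. For $N_+$,
Grigoriev, Hirsch and Pasechnik (2002) and Pitassi and Segerlind (2007) obtained
exponential bounds for tree-like proofs, in which a cut must be derived again
each time it is used. The latter paper also shows that tree-like $N_+$-proofs do
not polynomially simulate Chv\'atal-Gomory cuts. As far as we know, the same
question for unrestricted proofs has remained open, even for $N$. The title of
Sheshadri (2026) announces exponential bounds for unrestricted proofs. The text we
could obtain under that arXiv number treats another subject, so we cannot compare
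bounds, and we claim no priority for the mere existence of an exponential bound.

In this paper we prove matching upper and lower bounds for unrestricted proofs.
Our main example is the program $\max\{e^Tx: 2e^Tx\le d\}$ of Jeroslow (1974),
with $d=2k+1$, which one Chv\'atal-Gomory cut solves. Closing its integrality gap
takes at least $\binom dk=\Theta(2^d/\sqrt d)$ cuts from $N_+$, and positive
semidefiniteness saves less than a factor of two (Theorem \ref{thm:exact}). So a
single constraint comes within a factor $O(\sqrt d)$ of the worst case over all
polytopes. Lowering the linear programming bound at all, or refuting $2e^Tx=d$,
takes $d^{\Theta(\log d)}$ cuts, with or without positive semidefiniteness
(Theorem \ref{thm:quasi}). This answers the simulation question for systems of
linear inequalities. The upper bound is part of a general quasi-polynomial
simulation of Chv\'atal-Gomory proofs with small coefficients. Finally, the
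infeasible example of Goemans and Tun\c{c}el has $2^d$ constraints; we give one
with polynomially many that needs $2^{\Omega(d)}$ cuts (Theorem \ref{thm:cnf}).

Section \ref{sec:def} contains the definitions. Upper bounds are proved in
Section \ref{sec:up} and lower bounds in Section \ref{sec:low}, with one counting
argument deferred to the Appendix. Section \ref{sec:open} says what is left open.

\section{Cutting-plane proofs based on $N$ and $N_+$}\label{sec:def}

We write $e$ for the all-ones vector, $e_j$ for a unit vector, and
$\hat x=(1,x^T)^T$, the new coordinate having index $0$. Logarithms are to base
$2$, and $d\ge2$. For a convex set $C\subseteq[0,1]^d$, not necessarily closed,
let $K(C)=\{0\}\cup\{\lambda\hat x:\lambda>0,\ x\in C\}$, and let $C_I$ be the
convex hull of the 0-1 points of $C$.

\begin{definition}[Lov\'asz and Schrijver (1991)]
$M(C)$ is the set of symmetric matrices $Y$ of order $d+1$ with
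$Ye_0=\mathrm{diag}(Y)$ and $Ye_i,\,Y(e_0-e_i)\in K(C)$ for $1\le i\le d$. Its
positive semidefinite members form $M_+(C)$. The sets $N(C)$ and $N_+(C)$ consist
of the $x$ with $\hat x=Ye_0$ for some $Y$ in $M(C)$ and $M_+(C)$, respectively.
\end{definition}

Both operators preserve inclusion, and for every $j$,
\[
C_I\subseteq N_+(C)\subseteq N(C)\subseteq
\mathrm{conv}\{x\in C: x_j\in\{0,1\}\}.
\]
An inequality is an {\em $N_+$-cut} for $C$ if it is valid for $N_+(C)$, and an
{\em $N$-cut} if it is valid for $N(C)$. It is a {\em simple cut} if, for some
$j$, it holds at all $x\in C$ with $x_j\in\{0,1\}$; these are the cuts of Balas,
Ceria and Cornu\'ejols (1993). Simple cuts are $N$-cuts, and $N$-cuts are
$N_+$-cuts.

\begin{definition}
A sequence of $L$ cuts for a polytope $P\subseteq[0,1]^d$ is a chain
$P=P_0\supseteq\cdots\supseteq P_L$ in which $P_t$ is obtained by adding one cut
for $P_{t-1}$. It {\em proves} the inequalities valid for $P_L$, and it
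{\em refutes} $P$ if $P_L=\emptyset$.
\end{definition}

Our upper bounds use simple cuts only. Our lower bounds allow $N_+$-cuts with
arbitrary real coefficients, so they apply to the number of lines in the dag-like
proof system $\mathrm{LS}_+$. We need two standard observations. The first is the
Schur complement argument of Goemans and Tun\c{c}el (2001, Section 4).

\begin{lemma}\label{lem:cov}
Let $x\in C$ and $\Sigma\succeq0$ satisfy $\Sigma_{ii}=x_i(1-x_i)$ for all $i$.
If $x+\Sigma e_i/x_i$ and $x-\Sigma e_i/(1-x_i)$ are in $C$ whenever $0<x_i<1$,
then $x\in N_+(C)$.
\end{lemma}

\begin{proof}
Add $\Sigma$ to the lower right block of $\hat x\hat x^T$. Since $\Sigma e_i=0$
when $x_i\in\{0,1\}$, the resulting matrix is in $M_+(C)$.
\end{proof}

\begin{lemma}\label{lem:helly}
Given an $N_+$-cut for a polytope $P$, one can choose at most $d^2$ of the
inequalities describing $P$ so that every 0-1 point violating the cut violates
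one of them.
\end{lemma}

\begin{proof}
Include the bounds $0\le x\le e$ in the description. The symmetric $Y$ with
$Y_{00}=1$ and $Ye_0=\mathrm{diag}(Y)$ form an affine space of dimension
$\binom{d+1}2$. To each inequality of $P$ associate the convex set of those
$Y\succeq0$ in this space for which $Ye_0$ violates the cut, while all $Ye_i$ and
$Y(e_0-e_i)$ satisfy the homogenized inequality. These sets have no common point.
By Helly's theorem, the same holds for at most $\binom{d+1}2+1\le d^2$ of them.
Now consider $Y=\hat x\hat x^T$ for a 0-1 point $x$ violating the cut.
\end{proof}

\section{Upper bounds on the number of cuts}\label{sec:up}

Simple cuts can imitate branching on variables; see Dash (2005) and Basu,
Conforti, Di Summa and Jiang (2020). We recall the argument for the exact count.

\begin{proposition}\label{prop:branch}
Consider a binary tree of faces of $[0,1]^d$, rooted at the cube, in which each
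internal node is split by fixing a variable. If $c^Tx\le\beta$ is valid for
$P\cap F$ at every leaf $F$, then it has a proof with one simple cut per internal
node. In particular, $2^d-1$ simple cuts prove any inequality valid for $P_I$.
\end{proposition}

\begin{proof}
Work upwards from the leaves. Let $P'$ be the current polytope, and suppose that
the inequality holds on the intersection of $P'$ with each child of a node $F$
split on $x_j$. The $\ell_1$-distance $\mathrm{dist}(x,F)$ is affine on the cube.
For large $\mu$, the inequality $c^Tx\le\beta+\mu\,\mathrm{dist}(x,F)$ holds at
all vertices of $P'\cap\{x_j=0\}$ and $P'\cap\{x_j=1\}$. It is therefore a simple
cut, and it enforces $c^Tx\le\beta$ on $F$.
\end{proof}

We next show that simple cuts can also imitate shallow branching on general
linear forms. Dadush and Tiwari (2020) and Fleming et al.\ (2021) did this for
Chv\'atal-Gomory cuts by sweeping a hyperplane through the polytope. We cannot
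round a right-hand side, so we sweep the level sets of a convex function instead.
The function is built from the usual lifting to a parabola.

Let $\Lambda$ and $1/\delta$ be positive integers. In a {\em query tree}, each
internal node carries a linear form $u$ with $|u|\le\Lambda$ on the cube, and has
one child for each {\em answer} $c\in\delta{\mathbb Z}\cap[-\Lambda,\Lambda]$. A
point $x\in[0,1]^d$ is {\em consistent} with a node if $|u(x)-c|\le\delta$ for
all forms and answers on the path to that node. A tree of depth at most $h$ has
at most $(3\Lambda/\delta)^h$ leaves.

\begin{lemma}\label{lem:tree}
Let a query tree have depth at most $h$, and put $\sigma=(\delta/4\Lambda)^{2h}$.
There are affine functions $f_\omega:[0,1]^d\to[-1,1]$, one for each leaf
$\omega$, such that $x$ is consistent with $\omega$ whenever
$f_\omega(x)\ge\max_{\omega'}f_{\omega'}(x)-\sigma$.
\end{lemma}

\begin{proof}
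For a tree with one node take $f_\omega=0$. Otherwise let $u$ be the form at the
root and $\kappa=(\delta/4\Lambda)^2$. Induction on $h$ gives functions
$f'_\omega$ for each subtree. For $\omega$ below the answer $c$, define the
affine function
\[
f_\omega=\frac{2cu-c^2}{4\Lambda^2}+\kappa f'_\omega
=\frac1{4\Lambda^2}\Big(u^2-(u-c)^2+\frac{\delta^2}4f'_\omega\Big).
\]
Then $|f_\omega|\le\frac34+\kappa\le1$. Suppose $f_\omega(x)$ is within
$\kappa^h$ of the maximum. Comparison with a leaf below the answer nearest to
$u(x)$ gives $(u(x)-c)^2\le\frac{\delta^2}4(1+2+\kappa^{h-1})\le\delta^2$.
Comparison with the other leaves below $c$ shows that $f'_\omega(x)$ is within
$\kappa^{h-1}$ of the maximum for that subtree, so induction handles the rest of
the path.
\end{proof}

Let $\langle s\rangle$ denote the distance from $s$ to the nearest integer.

\begin{lemma}\label{lem:search}
Let $a\in{\mathbb Z}^d$, $\|a\|_1\le\Lambda$ and $h=\lceil\log d\rceil$. There is
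a query tree of depth at most $h$, with an index $j(\omega)$ at each leaf, such
that $0<x_{j(\omega)}<1$ whenever $x$ is consistent with $\omega$ and
$\langle a^Tx\rangle\ge4^h\delta$.
\end{lemma}

\begin{proof}
Write $u_A(x)=\sum_{j\in A}a_jx_j$. At a node of depth $i$ we keep a set $A$ of
at most $2^{h-i}$ indices such that $\langle u_A(x)\rangle\ge\tau:=4^{h-i}\delta$
for all consistent $x$ with $\langle a^Tx\rangle\ge4^h\delta$. If $|A|>1$, split
$A$ evenly into $A_1,A_2$ and query $u_{A_1}$. Continue with $A_1$ if the answer
has $\langle c\rangle\ge\tau/2$, and with $A_2$ otherwise. The chosen form is at
distance at least $\tau/2-\delta\ge\tau/4$ from the integers. When $A=\{j\}$, the
number $a_jx_j$ is not an integer.
\end{proof}

\begin{theorem}\label{thm:round}
Let $a\in{\mathbb Z}^d$, $\|a\|_1\le\Lambda$, $b\in{\mathbb Z}$ and
$0<\epsilon\le\frac12$. If $a^Tx\le b+1-\epsilon$ is valid for $P$, then
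$(d\Lambda/\epsilon)^{O(\log d)}$ simple cuts prove $a^Tx<b+\epsilon$.
\end{theorem}

\begin{proof}
Apply Lemmas \ref{lem:search} and \ref{lem:tree} with
$1/\delta=\lceil2\cdot4^h/\epsilon\rceil$, and put
$g_\omega(x)=a^Tx+\frac\epsilon8f_\omega(x)$. Suppose that all the inequalities
$g_\omega\le\theta$ hold on the current polytope, where
$\theta\ge b+\frac34\epsilon$. This is true initially with $\theta=b+1$.

Let a point $x$ of that polytope satisfy $g_\omega(x)>\theta-\epsilon\sigma/8$.
Then $f_\omega(x)$ is within $\sigma$ of the maximum, and
$b+\epsilon/2\le a^Tx\le b+1-\epsilon$. Hence $0<x_{j(\omega)}<1$. This says that
$g_\omega\le\theta-\epsilon\sigma/8$ is a simple cut. One cut per leaf thus
lowers $\theta$ by $\epsilon\sigma/8$. After at most $8/(\epsilon\sigma)+1$ such
rounds, $\theta<b+\frac34\epsilon$, and so $a^Tx<b+\epsilon$.
\end{proof}

\begin{corollary}\label{cor:sim}
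Let $a_t^Tx\le b_t$, $1\le t\le T$, be integral inequalities with
$\|a_t\|_1\le\Lambda$, the last being $0\le-1$. Suppose that each is either valid
for $P$ or a Chv\'atal-Gomory cut
\[
a_t=\frac1q\sum_{s<t}\lambda_sa_s,\qquad
b_t=\Big\lfloor\frac1q\sum_{s<t}\lambda_sb_s\Big\rfloor,
\]
with integers $1\le q\le\Lambda$ and $\lambda_s\ge0$, $\sum_s\lambda_s\le\Lambda$.
Then $T(d\Lambda)^{O(\log d)}$ simple cuts refute $P$.
\end{corollary}

\begin{proof}
Let $\epsilon=1/(2\Lambda)$. We prove $a_t^Tx\le b_t+\epsilon$ for each $t$ in
turn. For a Chv\'atal-Gomory cut, the earlier inequalities give
$qa_t^Tx\le\sum_s\lambda_sb_s+\frac12\le q(b_t+1)-\frac12$. So
$a_t^Tx\le b_t+1-\epsilon$, and Theorem \ref{thm:round} applies.
\end{proof}

\subsection{Example 1: Jeroslow's knapsack}\label{sec:ex1}

For $1\le k<d$, let
\[
P(d,k)=\{x\in[0,1]^d: e^Tx\le k+\tfrac12\}.
\]
Its integer hull is $\{x\in[0,1]^d:e^Tx\le k\}$. For $d=2k+1$ we also consider
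the face
\[
H(d)=\{x\in[0,1]^d: e^Tx=d/2\},
\]
which has no 0-1 point. Branch on $x_1,x_2,\ldots$ until $k+1$ variables have
received the same value. This tree has $\binom{2k+2}{k+1}=2\binom dk$ leaves. By
Proposition \ref{prop:branch}, $2\binom dk-1$ simple cuts for $P(d,k)$ prove
$e^Tx\le k$. By Theorem \ref{thm:round}, $(d/\epsilon)^{O(\log d)}$ simple cuts
prove $e^Tx<k+\epsilon$. In particular, $d^{O(\log d)}$ simple cuts refute $H(d)$.

\subsection{Example 2: Tseitin polytopes}

Take a connected graph with $d$ edges and maximum degree $\Delta$, and charges
$b_v\in\{0,1\}$ on its vertices with an odd sum. Let $\partial U$ be the set of
edges leaving a vertex set $U$. The Tseitin polytope is the subset of $[0,1]^d$
given by $\sum_{i\in\partial v}|x_i-\xi_i|\ge1$, for all $v$ and all
$\xi\in\{0,1\}^{\partial v}$ whose parity differs from $b_v$. On expanders, its
tree-like $N_+$-refutations have exponential size (Pitassi and Segerlind (2007)).
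Reuse of cuts changes this.

\begin{corollary}
For fixed $\Delta$, every Tseitin polytope is refuted by $d^{O(\log d)}$ simple
cuts.
\end{corollary}

\begin{proof}
We adapt the bisection of Beame et al.\ (2018). Let $\Lambda=d$ and
$1/\delta=100\Delta\cdot4^{\lceil\log d\rceil}$, and write $x(S)=\sum_{i\in S}x_i$.
We keep a vertex set $U$ and an integer, of parity opposite to
$\sum_{v\in U}b_v$, that is within $1/7$ of $x(\partial U)$ for all consistent
$x$. We start with the whole vertex set and the integer $0$.

Split $U$ evenly into $U_1,U_2$, let $S$ be the set of edges between them, and
query $x(\partial U_1)$, $x(\partial U_2)$ and $x(S)$. If some answer has
$\langle c\rangle\ge1/8$, finish with Lemma \ref{lem:search} for that form.
Otherwise each form is within $1/7$ of a known integer. Since $5/7<1$, the
identity $x(\partial U_1)+x(\partial U_2)=x(\partial U)+2x(S)$ holds for these
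integers too. Hence $U_1$ or $U_2$ can replace $U$.

When $U=\{v\}$, query $x_i$ for all $i\in\partial v$. An answer in
$[2\delta,1-2\delta]$ identifies a fractional coordinate. If there is none, then
on $\partial v$ every consistent point is within $\ell_1$-distance
$3\Delta\delta$ of a 0-1 vector. That vector has the wrong parity, so the point
is outside the polytope.

The tree has depth $O(\log d)$, and each leaf has a coordinate that is fractional
at all consistent points of the polytope. As in Theorem \ref{thm:round}, once all
$f_\omega\le\theta$ are known, each $f_\omega\le\theta-\sigma$ is a simple cut.
We lower $\theta$ from $1$ to below $-1$.
\end{proof}

\section{Lower bounds on the number of cuts}\label{sec:low}

In each of the following arguments, we limit what a single cut can achieve. No
assumption is made on how often it is used afterwards.

\subsection{Example 1, continued: Closing the gap}

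\begin{theorem}\label{thm:exact}
Every proof of $e^Tx\le k$ from $P(d,k)$ has at least $\binom dk$ $N_+$-cuts. For
$d=2k+1$, the least numbers of simple cuts, of $N$-cuts and of $N_+$-cuts that
prove this inequality all lie between $\binom dk$ and $2\binom dk-1$.
\end{theorem}

\begin{proof}
Let $\cal U$ be the set of 0-1 vectors with $k$ ones; it is contained in every
$P_t$. Call $u\in\cal U$ {\em open at time $t$} if, for some $\delta>0$, we have
$u+\delta e_j\in P_t$ for all $j$ with $u_j=0$. All of $\cal U$ is open at time
$0$, and none of it at the end. We show that each cut closes at most one vector.

Suppose that the $t$th cut, $c^Tx\le\beta$, closes two distinct vectors $u$ and
$u'$. Then $c^Tu=\beta$, and $c_j>0$ for some $j$ with $u_j=0$. If $u_i=1$, then
$u-e_i+e_j$ satisfies the cut, so $c_i\ge c_j>0$. The same applies to $u'$. The
coordinatewise maximum $w$ of $u$ and $u'$ therefore has $c^Tw>\beta$. Let
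\[
Y=\hat u\hat u^T+\hat u'\hat u'^T+\delta\,\hat w\hat w^T.
\]
Then $Y\succeq0$ and $Ye_0=\mathrm{diag}(Y)$. Each of $Ye_i$ and $Y(e_0-e_i)$ is
the sum of a subset of $\{\hat u,\hat u',\delta\hat w\}$. The term $\delta\hat w$
never occurs alone, because $w_i\in\{u_i,u'_i\}$. As $u$ and $u'$ are open at
time $t-1$, both $\hat u+\delta\hat w$ and $\hat u'+\delta\hat w$ are in
$K(P_{t-1})$ for small $\delta>0$. Hence $Y\in M_+(P_{t-1})$. But
$(u+u'+\delta w)/(2+\delta)$ violates the cut, a contradiction. The upper bound
was proved in Section \ref{sec:ex1}.
\end{proof}

With Proposition \ref{prop:branch}, this places the worst case in dimension $d$
between $\binom d{\lfloor d/2\rfloor}$ and $2^d-1$ for all three kinds of cuts.
The lower bound stays exponential if an exponentially small error is allowed.

\begin{theorem}\label{thm:gap}
After any $L<\frac1d\binom dk$ $N_+$-cuts for $P(d,k)$,
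\[
\max\{e^Tx:x\in P_L\}\ \ge\ k+\frac1{2L+2}.
\]
\end{theorem}

\begin{proof}
Let $\rho_t=1/(2t+2)$. Now call $u\in\cal U$ open at time $t$ if
$u+\rho_te_j\in P_t$ for all $j$ with $u_j=0$. It suffices to show that at most
$d$ vectors are open at time $t-1$ but not at time $t$. Vectors of $\cal U$ that
pairwise differ in exactly two coordinates have the nonsingular Gram matrix
$I+(k-1)ee^T$, so there are at most $d$ of them. Suppose, then, that the $t$th
cut $c^Tx\le\beta$ closes $u$ and $u'$, where $A=\{i:u_i>u'_i\}$ and
$A'=\{i:u_i<u'_i\}$ have size $r\ge2$. Put $D=A\cup A'$ and
\[
s=\frac1{2t+1},\qquad \alpha=\frac{r+s}{2r},\qquad \bar\alpha=1-\alpha,\qquad
x=\frac{u+u'}2+\frac s{2r}\sum_{i\in D}e_i .
\]

First, $x$ violates the cut. For some $j$ with $u_j=0$, the number $\gamma=c_j$
satisfies $c^Tu+\rho_t\gamma>\beta$. Since $u-e_i+e_j$ satisfies the cut,
$c_i>(1-\rho_t)\gamma$ for $i\in A$. The same holds for $u'$ and $A'$ with some
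$\gamma'$. As $s(1-\rho_t)=\rho_t$,
\[
c^Tx>\beta-\rho_t\frac{\gamma+\gamma'}2+s(1-\rho_t)\frac{\gamma+\gamma'}2=\beta .
\]

Next, $P_{t-1}$ contains every $w\in[0,1]^d$ with $e^Tw=k+s$ and
$b:=\sum_{i:u_i=1}(1-w_i)\le s$. Indeed, write $w=u+p-q$ with $p,q\ge0$, where
$p$ is supported on the zeros of $u$ and $q$ on its ones. Then $e^Tq=b$ and
$e^Tp=s+b$. Since $(1-s)\rho_{t-1}=s$,
\[
w=(1-s)\Big(u+\frac{\rho_{t-1}\,p}{s+b}\Big)
+b\Big(u+\frac p{s+b}-\frac qb\Big)+(s-b)u,
\]
where the middle term is omitted if $b=0$. The first point is in $P_{t-1}$
because $u$ is open, and the others are in the integer hull. The same statement
holds with $u'$ in place of $u$.

Finally, define a matrix $Z\succeq0$ indexed by $D$. It has $\bar\alpha$ on the
diagonal, $\bar\alpha(1-\frac s{r-1})$ at the other positions of $A\times A$ and
$A'\times A'$, and $0$ elsewhere. Its row sums equal $2r\bar\alpha^2$. So
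$\Sigma=Z-\bar\alpha^2ee^T$ satisfies $\Sigma e=0$, $\Sigma\succeq0$ and
$\Sigma_{ii}=\alpha\bar\alpha$. Extend $\Sigma$ by zeros. For $i\in A$, the two
points of Lemma \ref{lem:cov} agree with $u$ and $u'$ outside $D$, and their
other coordinates are
\[
\begin{array}{c|ccc}
 & i & A\setminus\{i\} & A'\\ \hline
x+\Sigma e_i/\alpha & 1 & 1-\frac{\bar\alpha s}{\alpha(r-1)} & \frac s{r\alpha}\\[3pt]
x-\Sigma e_i/\bar\alpha & 0 & \frac s{r-1} & 1
\end{array}
\]
Both have coordinate sum $k+s$. They lie in $P_{t-1}$ by the preceding paragraph,
applied to $u$ and to $u'$ respectively, and hence so does $x$. The case
$i\in A'$ is symmetric. Thus $x\in N_+(P_{t-1})$, a contradiction.
\end{proof}

\subsection{Example 1, continued: Refuting the equation}

The last two proofs rely on feasible 0-1 points, and $H(d)$ has none. A different
argument shows that the upper bound of Section \ref{sec:ex1} is tight up to the
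constant in the exponent.

\begin{theorem}\label{thm:quasi}
Let $d=2k+1$. Every refutation of $H(d)$ has at least $d^{(1/16-o(1))\log d}$
$N_+$-cuts, and so does every proof of $e^Tx<d/2$ from $P(d,k)$. For both tasks,
$d^{O(\log d)}$ simple cuts suffice.
\end{theorem}

One Chv\'atal-Gomory cut refutes $H(d)$. So the overhead in Corollary
\ref{cor:sim} is of the right order when $\Lambda$ is polynomial in $d$, even if
$N_+$-cuts are allowed. Positive semidefiniteness enters the proof only through
the next lemma.

\begin{lemma}\label{lem:key}
Let $C\subseteq[0,1]^d$ be convex. Let $p,p'\in C$ agree outside a nonempty index
set $J$, with $\{p_j,p'_j\}=\{0,1\}$ for $j\in J$, and put $z=(p+p')/2$. Suppose
that, for each $j\in J$, the point $z$ is a convex combination of points $w\in C$
with $w_j=\frac12$ and all other coordinates in $\{0,1\}$. Then $z\in N_+(C)$.
\end{lemma}

\begin{proof}
Let $Y_j$ be the corresponding convex combination of the matrices
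$\hat w\hat w^T$. Put $v=(\hat p-\hat p')/2$ and $Y=\sum_{j\in J}Y_j+vv^T$. Then
$Y\succeq0$ and $Ye_0=|J|\hat z$. Since $\mathrm{diag}(Y_j)=\hat z-\frac14e_j$
and $\mathrm{diag}(vv^T)=\frac14\sum_{j\in J}e_j$, we have
$\mathrm{diag}(Y)=Ye_0$.

All the vectors $Y_je_i$ and $Y_j(e_0-e_i)$ are in $K(C)$. For $i\notin J$, the
term $vv^T$ contributes nothing to $Ye_i$ or $Y(e_0-e_i)$. For $i\in J$, the
matrix $Y_i+vv^T$ maps $e_i$ and $e_0-e_i$ to $\frac12(\hat z\pm v)$, that is, to
$\frac12\hat p$ and $\frac12\hat p'$ in some order. Hence $Y\in M_+(C)$.
\end{proof}

Consider a partition of $H(d)$ into convex sets, which we call {\em cells}. Let
$V_j$ be the set of points of $H(d)$ whose only fractional coordinate is
$x_j=\frac12$, and let ${\cal Z}=H(d)\cap\{0,\frac12,1\}^d$. For $z\in\cal Z$,
let $m(z)+1$ be the number of coordinates equal to $\frac12$. If $C$ is the cell
of $z$, define
\[
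R_j(z)=\{y:\ y\in V_j\cap C,\ 2z-y\in V_j\cap C\},\qquad
G(z)=\{j:R_j(z)\ne\emptyset\}.
\]

\begin{proposition}\label{prop:count}
If $|R_j(z)|\le2^{m(z)+1-|G(z)|}$ for all $z\in\cal Z$ and all $j$, then the
partition has at least $d^{(1/16-o(1))\log d}$ cells.
\end{proposition}

The proposition is proved in the Appendix. We now deduce Theorem \ref{thm:quasi}.

\begin{proof}
Given a refutation with $L$ cuts, the convex sets $P_{t-1}\setminus P_t$
partition $H(d)$ into at most $L$ cells. Such a cell $C$ has $N_+(C)=\emptyset$,
since $N_+(C)\subseteq C\cap N_+(P_{t-1})\subseteq C\cap P_t$.

Let $z\in{\cal Z}\cap C$. The members of $R_j(z)$ agree with $z$ where $z$ is
integral. They take 0-1 values on the $m(z)+1-|G(z)|$ fractional coordinates of
$z$ outside $G(z)$. If the hypothesis of Proposition \ref{prop:count} failed, two
members $y,y'$ would thus differ exactly on a nonempty set $J\subseteq G(z)$. The
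points
\[
p=\tfrac12\big(y+(2z-y')\big),\qquad p'=\tfrac12\big(y'+(2z-y)\big)
\]
of $C$ would then satisfy the assumptions of Lemma \ref{lem:key}, giving
$z\in N_+(C)$. So the proposition applies and bounds $L$.

By monotonicity of $N_+$, cuts that prove $e^Tx<d/2$ from $P(d,k)$ also refute
its subset $H(d)$. The upper bounds are in Section \ref{sec:ex1}.
\end{proof}

\subsection{Example 3: Infeasible systems of clauses}

A {\em literal} is $x_i$ or $1-x_i$. A {\em clause} is an inequality saying that
the sum of a set of literals is at least $1$.

\begin{theorem}\label{thm:cnf}
For all large even $d$, there is a polytope in $[0,1]^d$ with no 0-1 point,
defined by $d^{O(1)}$ clauses of $O(\log d)$ literals each, whose refutations all
have $2^{\Omega(d)}$ $N_+$-cuts.
\end{theorem}

By Proposition \ref{prop:branch}, the exponent has the best possible order.
Random clauses of logarithmic width were shown to be hard for Chv\'atal-Gomory
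cuts by Hrube\v{s} and Pudl\'ak (2017) and by Fleming, Pankratov, Pitassi and
Robere (2017). We use the bottleneck counting of Haken and Cook (1999), in the
form given by Sokolov (2024). What we add is that this count tolerates the $d^2$
premises of Lemma \ref{lem:helly} and still gives a linear exponent.

\begin{proof}
Let $d=2n$ and $x=(y,z)$ with $y,z\in{\mathbb R}^n$. Put
$r=\lceil12\log n\rceil$, $w=\lfloor n/(256r)\rfloor$ and $m=2n4^r$. Form $m$
clauses, each from $r$ literals in $y$ and $r$ literals in $z$, all drawn
uniformly and independently. The expected number of feasible 0-1 points is
$4^n(1-4^{-r})^m=o(1)$.

For $i\le w$, the probability that $i$ given clauses involve fewer than $ir/2$ of
the $y$-variables is at most $2^{ir}(ir/n)^{ir/2}\le2^{-3ir}$, and likewise for
$z$. Since $\sum_{i\ge1}m^i2^{-3ir}=o(1)$, we can fix a system with no 0-1
solution in which any $i\le w$ clauses involve at least $ir/2$ variables of each
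kind.

Take a refutation with $L$ cuts and append the cut $0\le-1$. We construct
decreasing sets $A_t,B_t$, starting from $A_0=B_0=\{0,1\}^n$, such that every
inequality describing $P_t$ has the following property.
\begin{itemize}
\item[$(*)$] For each $y\in A_t$ there are at most $w$ clauses such that every
point of $\{y\}\times B_t$ violating the inequality violates one of them. The
same holds for each $z\in B_t$ and the points of $A_t\times\{z\}$.
\end{itemize}
This is clear for $t=0$, and it is preserved when the sets shrink. By Lemma
\ref{lem:helly}, the $t$th cut satisfies $(*)$ on $A_{t-1}\times B_{t-1}$ with
$d^2w$ in place of $w$. Call $y\in A_{t-1}$ or $z\in B_{t-1}$ {\em bad} if $w$
clauses do not suffice for it. Deleting the bad elements gives $A_t$ and $B_t$.

To count the bad $y$, let $T_y$ be the set of $z\in B_{t-1}$ such that $(y,z)$
violates the cut. These sets form a chain under inclusion. We claim that, for
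$i\le w$, the bad $y$ can be divided into at most $(d^2w)^i$ groups, each with a
set $\Gamma$ of $i$ clauses whose $y$-literals vanish on the whole group. This is
trivial for $i=0$. Given a group with $i<w$, choose a member $y^*$ with $T_{y^*}$
smallest. As $y^*$ is bad, there is $z\in T_{y^*}$ such that $(y^*,z)$ satisfies
all of $\Gamma$, necessarily through $z$-literals. For every $y$ in the group,
$(y,z)$ violates the cut and satisfies $\Gamma$. So it violates a clause outside
$\Gamma$ among the at most $d^2w$ clauses attached to $z$. Splitting the group
according to this clause proves the claim.

For $i=w$, a group has at most $2^{n-wr/2}$ members. Since
$d^2w\le n^3\le2^{r/4}$, at most $2^{n-wr/4}$ vectors $y$ are bad at each step,
and the same holds for $z$. Suppose $L+1\le2^{wr/4-1}$. Then $A_{L+1}$ and
$B_{L+1}$ each have at least $2^{n-1}$ elements. But $(*)$ for $0\le-1$ gives
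$|B_{L+1}|\le w2^{n-r/2}<2^{n-1}$. Hence $L+1>2^{wr/4-1}=2^{\Omega(d)}$.
\end{proof}

\section{Remaining questions}\label{sec:open}

For proving a valid inequality, we have determined the worst case up to a factor
$O(\sqrt d)$. For refuting polynomially many constraints, we have determined only
the order of the exponent, and we do not know whether $2^{(1-o(1))d}$ cuts can be
necessary. The separation in Theorem \ref{thm:quasi} uses a linear equation as
input; we have not proved it for inputs consisting of clauses. We also do not
know whether Chv\'atal-Gomory refutations with large coefficients can be
exponentially shorter than refutations by $N_+$-cuts.

\begin{center}{\bf References}\end{center}
{\parindent=0pt \parskip=3pt

Balas, E., S. Ceria and G. Cornu\'ejols (1993). A lift-and-project cutting plane
algorithm for mixed 0-1 programs. {\em Math. Prog.} {\bf 58} 295--324.

Basu, A., M. Conforti, M. Di Summa and H. Jiang (2020). Complexity of
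branch-and-bound and cutting planes in mixed-integer optimization.
arXiv:2003.05023.

Beame, P., N. Fleming, R. Impagliazzo, A. Kolokolova, D. Pankratov, T. Pitassi
and R. Robere (2018). Stabbing planes. {\em Proc. ITCS}.

Cook, W. and S. Dash (2001). On the matrix-cut rank of polyhedra.
{\em Math. Oper. Res.} {\bf 26} 19--30.

Dadush, D. and S. Tiwari (2020). On the complexity of branching proofs.
{\em Proc. CCC}.

Dash, S. (2005). Exponential lower bounds on the lengths of some classes of
branch-and-cut proofs. {\em Math. Oper. Res.} {\bf 30} 678--700.

Fleming, N., M. G\"o\"os, R. Impagliazzo, T. Pitassi, R. Robere, L.-Y. Tan and
A. Wigderson (2021). On the power and limitations of branch and cut.
arXiv:2102.05019.

Fleming, N., D. Pankratov, T. Pitassi and R. Robere (2017). Random
$\Theta(\log n)$-CNFs are hard for cutting planes. {\em Proc. FOCS}.

Goemans, M. X. and L. Tun\c{c}el (2001). When does the positive semidefiniteness
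constraint help in lifting procedures? {\em Math. Oper. Res.} {\bf 26} 796--815.

Grigoriev, D., E. A. Hirsch and D. V. Pasechnik (2002). Complexity of
semialgebraic proofs. {\em Moscow Math. J.} {\bf 2} 647--679.

Haken, A. and S. A. Cook (1999). An exponential lower bound for the size of
monotone real circuits. {\em J. Comput. System Sci.} {\bf 58} 326--335.

Hrube\v{s}, P. and P. Pudl\'ak (2017). Random formulas, monotone circuits, and
interpolation. {\em Proc. FOCS}.

Jeroslow, R. G. (1974). Trivial integer programs unsolvable by branch-and-bound.
{\em Math. Prog.} {\bf 6} 105--109.

Lov\'asz, L. and A. Schrijver (1991). Cones of matrices and set-functions and 0-1
optimization. {\em SIAM J. Optim.} {\bf 1} 166--190.

Pitassi, T. and N. Segerlind (2007). Exponential lower bounds and integrality
gaps for tree-like Lov\'asz-Schrijver procedures. ECCC TR07-107.

Sheshadri, K. (2026). arXiv:2607.23471, listed as: Exponential lower bounds for
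DAG-like Lov\'asz-Schrijver proofs with squares.

Sokolov, D. (2024). Random $(\log n)$-CNF are hard for cutting planes (again).
{\em Proc. STOC}.
\par}

\appendix
\section*{APPENDIX}
\renewcommand{\thesection}{A}
\setcounter{theorem}{0}

Here we prove Proposition \ref{prop:count}. We measure how likely a point of
$V_j$ is to stay in its cell when its integral coordinates are flipped at random.
We then show that, on average, this probability drops by a power of $d$ at each
of $\Omega(\log d)$ doublings of the flipping rate.

Let $L$ be the number of cells, $n=d-1$ and $V=\bigcup_jV_j$. Then $n$ is even
and $|V|=(n+1)\binom n{n/2}\ge2^n$. A {\em class} is a nonempty intersection of
some $V_j$ with a cell, so there are at most $dL$ classes. Deleting coordinate
$j$ identifies a class with a subset of $\{0,1\}^n$. For $y\in V$ in the class
$B(y)$, and $0<\lambda\le1$, define
\[
W_y(\lambda)=\sum_{x\in B(y)}\lambda^{\|x-y\|_1},\qquad
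q_y(\lambda)=\frac{W_y(\lambda)}{(1+\lambda)^n},\qquad
\eta(\lambda)=-\frac1{|V|}\sum_{y\in V}\log q_y(\lambda).
\]

\begin{lemma}\label{lem:eta}
$0\le\eta(\lambda)\le\log(dL)$.
\end{lemma}

\begin{proof}
Fix a class $B\subseteq\{0,1\}^n$. Let $S$ contain each coordinate independently
with probability $2\lambda/(1+\lambda)$. Let $\pi_S(y)$ be the density of $B$ in
the subcube through $y$ with free coordinates $S$. Resampling the coordinates in
$S$ uniformly flips each coordinate with probability $\lambda/(1+\lambda)$. Hence
$q_y(\lambda)={\mathbb E}\,\pi_S(y)\le1$.

For fixed $S$, each subcube that meets $B$ contributes its cardinality to
$\sum_{y\in B}1/\pi_S(y)$, so this sum is at most $2^n$. By convexity,
$\sum_{y\in B}1/q_y(\lambda)\le2^n$. The average of $1/q_y(\lambda)$ over $V$ is
thus at most $dL$, and concavity of the logarithm finishes the proof.
\end{proof}

\begin{lemma}\label{lem:total}
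For $0<\lambda\le1/(2\sqrt n)$,
\[
\sum_{z\in\cal Z}(4\lambda)^{m(z)}\le\frac{3|V|(1+2\lambda)^n}{2\lambda n}.
\]
\end{lemma}

\begin{proof}
The number $m(z)$ is always even, and $(i+1)\binom i{i/2}2^{-i}$ increases over
even $i$. So the number of $z$ with $m(z)=m$ is
\[
\binom{n+1}{m+1}\binom{n-m}{(n-m)/2}
\le\binom{n+1}{m+1}\frac{2^{-m}|V|}{n-m+1}
=\binom{n+2}{m+1}\frac{2^{-m}|V|}{n+2}.
\]
The sum is therefore at most $|V|(1+2\lambda)^{n+2}/(2\lambda(n+2))$, and
$(1+2\lambda)^2\le3$.
\end{proof}

\begin{lemma}\label{lem:double}
Assume the hypothesis of Proposition \ref{prop:count}. For $0<\alpha<1$ and
$0<\lambda\le1/(2\sqrt n)$,
\[
\eta(2\lambda)\ge(1-\alpha)\,\eta(\lambda)+\tfrac12\log(\alpha\lambda n/4).
\]
\end{lemma}

\begin{proof}
Put $\varrho_j(z)=|R_j(z)|2^{-m(z)}$. Fix $y\in V_j$, and let
${\cal Z}(y)=\{z:y\in R_j(z)\}$. Because cells are convex, $x\mapsto(x+y)/2$ is a
bijection from $B(y)$ to ${\cal Z}(y)$, and $m((x+y)/2)=\|x-y\|_1$. Hence
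\begin{equation}\label{eq:first}
\sum_{z\in{\cal Z}(y)}(2\lambda)^{m(z)}=W_y(2\lambda).
\end{equation}
If $z\in{\cal Z}(y)$ and $x\in R_j(z)$, then $x$ and $x'=2z-x$ are in $B(y)$, and
$\|x-y\|_1+\|x'-y\|_1=m(z)$. The pair $(x,x')$ determines $z$. Hence
\begin{equation}\label{eq:second}
\sum_{z\in{\cal Z}(y)}(2\lambda)^{m(z)}\varrho_j(z)\le W_y(\lambda)^2.
\end{equation}
The function $\varrho\mapsto\varrho^{\alpha-1}$ is convex and decreasing. By
Jensen's inequality, (\ref{eq:first}) and (\ref{eq:second}) give
\[
W_y(2\lambda)^{2-\alpha}\,W_y(\lambda)^{2\alpha-2}
\le\sum_{z\in{\cal Z}(y)}(2\lambda)^{m(z)}\varrho_j(z)^{\alpha-1}.
\]
Sum this over $y\in V$. A pair $(z,j)$ occurs $2^{m(z)}\varrho_j(z)$ times on the
right, so
\begin{equation}\label{eq:third}
\sum_{y\in V}W_y(2\lambda)^{2-\alpha}\,W_y(\lambda)^{2\alpha-2}
\le\sum_{z\in\cal Z}(4\lambda)^{m(z)}\sum_{j\in G(z)}\varrho_j(z)^\alpha.
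\end{equation}
If $g=|G(z)|\ge1$, the hypothesis bounds the inner sum by $g2^{-\alpha(g-1)}$.
This is at most $2/\alpha$, since
$2^{\alpha(g-1)}\ge1+\alpha(g-1)/2\ge\alpha g/2$.

Passing from $W_y$ to $q_y$ on the left of (\ref{eq:third}) produces the factor
\[
(1+2\lambda)^n\Big(\frac{1+2\lambda}{(1+\lambda)^2}\Big)^{n(1-\alpha)}
\ge(1+2\lambda)^n(1-n\lambda^2)\ge\tfrac34(1+2\lambda)^n.
\]
With Lemma \ref{lem:total}, we obtain
\[
\frac1{|V|}\sum_{y\in V}q_y(2\lambda)^{2-\alpha}\,q_y(\lambda)^{2\alpha-2}
\le\frac4{\alpha\lambda n}.
\]
The arithmetic-geometric mean inequality now yields
$(2-\alpha)\eta(2\lambda)\ge(2-2\alpha)\eta(\lambda)+\log(\alpha\lambda n/4)$.
The lemma follows because $\eta(2\lambda)\ge0$.
\end{proof}

To finish the proof of Proposition \ref{prop:count}, let $n$ be large and put
\[
\alpha=\frac1{\log^2n},\qquad s=\lfloor\log(\alpha\sqrt n)\rfloor-3,\qquad
\lambda_i=\frac{2^{i+2}}{\alpha n}.
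\]
For $1\le i\le s$ we have $\lambda_i\le1/(2\sqrt n)$, so Lemma \ref{lem:double}
gives $\eta(\lambda_{i+1})\ge(1-\alpha)\eta(\lambda_i)+i/2$. Since
$s=(\frac12-o(1))\log d$, Lemma \ref{lem:eta} implies
\[
\log(dL)\ge\eta(\lambda_{s+1})\ge(1-\alpha)^s\,\frac{s(s+1)}4
=\Big(\frac1{16}-o(1)\Big)\log^2d,
\]
which is the required bound. \hspace*{\fill}\rule{7pt}{7pt}

\end{document}
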